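# Pseudo-random potentials $f(\omega n^\rho+\theta)$ localise for every nonconstant Lipschitz profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sequences with a rapidly turning phase are a standard deterministic substitute for disorder. The basic example is the half-line Schrödinger operator with potential $f(\omega n^\rho+\theta)$, where $\rho>1$ is not an integer. It is expected to localise however weak the potential. For smooth profiles $f$, published results need strong coupling or discard a set of energies of positive measure. This article treats every nonconstant Lipschitz profile and every such phase. We prove that the Lyapunov exponent exists and is positive at almost every energy. Consequently there is never absolutely continuous spectrum, and for almost every boundary condition the spectrum is pure point with exponentially decaying eigenfunctions. The main step is a rigidity theorem at a single energy. Its proof makes the local frequency complex and bounds a Toeplitz determinant by a Dirichlet energy.

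## 1 Introduction

Arbitrarily weak random disorder localises waves on a one dimensional lattice. How much randomness is really needed? A classic test of this question (Griniasty & Fishman 1988, Thouless 1988, Brenner & Fishman 1992) is the operator on $\ell^2(\mathbb N)$
$$
(H_\beta u)(n)=u(n+1)+u(n-1)+f(\omega n^\rho+\theta)\,u(n),\qquad u(0)=\beta u(1),\tag{1}
$$
with a periodic profile $f$ and a non-integer power $\rho>1$. Those studies of the cosine profile suggest localisation at every coupling.

The rigorous results are more limited. For $f=2\lambda\cos2\pi x$, Last & Simon (1999) excluded absolutely continuous spectrum when $\lambda>1$. For small $\lambda$ and $1<\rho<2$, Bourgain (2000) obtained a positive Lyapunov exponent outside a set of energies of small measure. For continuous $f$, Krüger (2009) showed that the spectrum is an interval. Krüger (2010) expressed the density of states and the Lyapunov exponent as averages over polynomial phases, and noted that a jump in $f$ excludes absolutely continuous spectrum (Remling 2011). Recent results at all couplings for quadratic phases use tangent or monotone profiles, which are also discontinuous (Shi & Wen 2026, arXiv:2612.36474).

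This article proves localisation of (1) for **every nonconstant Lipschitz $f$, every non-integer $\rho>1$, every $\omega\ne0$ and every $\theta$**, for almost every boundary condition $\beta$ (Theorem 13). There is no condition on the size of $f$.

Near each site the phase is almost a polynomial, whose coefficients drift through all possible values (Section 2). If the Lyapunov exponent vanished on a set of positive measure, then at some energy the local dynamics would be conjugate to rotations at almost every frequency. Sections 3–4 prove that this happens only for constant $f$. Section 5 deduces positivity of the averaged exponent, and Section 6 transfers it to the operator (1).

A by-product concerns a conjecture of Last and Simon, recorded by Krüger (2009) under the question of whether Hofstadter's butterfly has wings. It asserts that no energy lies in the absolutely continuous spectrum of all almost Mathieu operators of a given coupling. Corollary 12 proves this up to a null set, for every profile.

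Several tools are borrowed. The determinant is a tau function in the sense of Segal & Wilson (1985), and our volume extends the block Toeplitz constant of Widom (1976). Lemma 6 is a one-particle form of the energy bound for loop group currents (Pressley & Segal 1986). The use of subharmonicity follows Herman (1983), and the mollification resembles that of Constantin, E & Titi (1994). The cosine serves as a running example.

## 2 A drifting frequency sweeps through spectral gaps

**Assumption 1.** The profile $f:\mathbb T=\mathbb R/\mathbb Z\to\mathbb R$ is Lipschitz and nonconstant. The power $\rho>1$ is not an integer, $r:=\lfloor\rho\rfloor$, $\omega\neq0$, and $\theta\in\mathbb R$.

At a real energy $E$, write
$$
g:=E-f,\qquad A(x):=\begin{bmatrix}g(x)&-1\\1&0\end{bmatrix},\qquad \varphi(y):=\omega y^\rho+\theta .
$$
The transfer matrices of (1) are $\mathcal A_N(E):=A(\varphi(N))\cdots A(\varphi(1))$.

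### 2.1 Polynomials describe the local potential

Following Krüger (2009, 2010), expand the phase about a site $n$. With $\Delta$ the forward difference, set
$$
a(n):=(\varphi(n),\Delta\varphi(n),\dots,\Delta^r\varphi(n))\in\mathbb T^{r+1},\qquad p_a(k):=\sum_{i=0}^ra_i\binom ki .
$$
For $j\ge1$, $|k|\le j$ and $n\ge2j+2r$, Newton's interpolation formula gives
$$
\varphi(n+k)=p_{a(n)}(k)+O(j^{r+1}n^{\rho-r-1})\pmod 1 .\tag{2}
$$

**Definition 2.** The *local model* $H^a$ is the Schrödinger operator on $\ell^2(\mathbb Z)$ with potential $f(p_a(k))$. Translation in $k$ maps $a_i\mapsto a_i+a_{i+1}$ for $i<r$, and fixes $a_r$. For irrational $a_r$ this map of $\mathbb T^r$ is ergodic (Furstenberg 1961). Let $\gamma(a_r,E)\geq0$ be the corresponding Lyapunov exponent, and define
$$
L(E):=\int_{\mathbb T}\gamma(a_r,E)\,da_r .
$$

Whatever the value of $r$, the local models include all the potentials $f(x+\alpha k)$.

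### 2.2 The cosine shows what must be proved

**Example (cosine).** Take $f=2\lambda\cos2\pi x$ with $\lambda>0$. At frequency $\alpha=0$ the local potentials include the constants $\pm2\lambda$, whose spectra overlap only in $|E|\le2-2\lambda$. At $\alpha=\frac12$ they include $2\lambda(-1)^k$, which has the gap $|E|<2\lambda$. So for $\lambda>\frac12$ the drifting frequency repeatedly places every energy outside a local spectrum.

For a general profile there is no formula for the gaps, and any given gap may close. We therefore need an argument that uses all frequencies together.

## 3 A Dirichlet energy bounds a Toeplitz determinant

Throughout this section $g$ is any real trigonometric polynomial.

Split $\mathcal U:=L^2(\mathbb T;\mathbb C^2)=\mathcal U_-\oplus\mathcal U_+$, where $\mathcal U_-$ is spanned by the modes $e^{2\pi ikx}$ with $k\le-1$. Let $\iota:\mathcal U_-\to\mathcal U$ be the inclusion and $P:=\iota\iota^*$. Let $D$ multiply mode $k$ by $k+\frac12$. Matrix functions $c$ act by multiplication, and $T(c):=\iota^*c\,\iota$.

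A *frame* is an injective map $X:\mathcal U_-\to\mathcal U$ such that $X-\iota$ has finitely many nonzero Fourier matrix entries. A *metric* is a smooth function $h$ on $\mathbb T$ whose values are real, positive definite, symmetric $2\times2$ matrices of determinant one.

The operator $T(A)$ has the banded inverse $\left[\begin{smallmatrix}0&1\\-1&T(g)\end{smallmatrix}\right]$. For $q=e^{-s-2\pi i\alpha}$ with $s>0$, we may thus define frames and determinants by
$$
X_0:=\iota,\qquad X_{n+1}:=q^{D}A\,X_n\,T(A)^{-1}q^{-D},\qquad \tau_n(q):=\det(\iota^*X_n).\tag{3}
$$
Conjugation by $q^D$ multiplies entry $(j,k)$ by $q^{j-k}$, so $\tau_n$ is a Laurent polynomial in $q$. The aim of this section is the next bound.

**Proposition 3 (energy bound).** *Let $h_\sigma$, $0\le\sigma\le s$, be a smooth path of metrics such that*
$$
h_s(x)=A(x)^{\mathsf T}h_0(x+\alpha)A(x).\tag{4}
$$
*Define its energy*
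$$
\mathcal E:=\int_0^s\!\!\int_{\mathbb T}\operatorname{tr}\Big[(h^{-1}\partial_\sigma h)^2+\frac{(h^{-1}\partial_xh)^2}{4\pi^2}\Big]dx\,d\sigma .
$$
*Then for all $n$,*
$$
\log|\tau_n(q)|\le\tfrac18n\,\mathcal E+\tfrac12\log\det\big(T(h_s)T(h_s^{-1})\big).
$$

**Example (cosine continued).** Here $\tau_1=1$ and $\tau_2=1-\lambda^2q$. When $\lambda=0$ and $|E|<2$, all $\tau_n=1$ and a constant invariant metric gives equality.

### 3.1 The real dynamics preserves a volume

Let $\mathcal S$ be the class of operators whose Fourier matrix entries decay faster than every power of $|j|+|k|$. It contains $[P,c]$ for smooth $c$. It is preserved under multiplication by $P$, by $D$ and by smooth functions, and traces of such products are cyclic. Also $S_1BS_2\in\mathcal S$ whenever $S_1,S_2\in\mathcal S$ and $B$ is bounded.

Put $J:=\left[\begin{smallmatrix}0&-i\\i&0\end{smallmatrix}\right]$. Every metric satisfies $JhJ=h^{-1}$. Since $T(g)$ is self-adjoint, $T(A)^*JT(A)=J$.

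For a metric $h$ and a frame $X$, the operator $Y:=X^*hX$ is positive and invertible, and $Y-T(h)\in\mathcal S$. Hence $YT(h^{-1})=1-S_1$ and $T(h^{-1})Y=1-S_2$ with $S_i\in\mathcal S$. It follows that
$$
Y^{-1}-T(h^{-1})=T(h^{-1})S_1+S_2Y^{-1}S_1\in\mathcal S .
$$

**Definition 4.** The *volume* of $X$ in the metric $h$ is
$$
\Phi(h,X):=\log\det(YJYJ).
$$

The determinant exists because $YJYJ-1\in\mathcal S$. It is positive because $Y$ and $JYJ$ are positive. In particular $\Phi(h,\iota)=\log\det(T(h)T(h^{-1}))$.

**Lemma 5.** *With $U:=e^{-2\pi i\alpha D}$,*
$$
\Phi\big(h,\,UAX\,T(A)^{-1}U^{-1}\big)=\Phi\big(A^{\mathsf T}h(\cdot+\alpha)A,\,X\big),\tag{5}
$$
$$
\Phi(h,X)\ge4\log|\det(\iota^*X)|-\Phi(h,\iota).\tag{6}
$$

*Proof.* Note that $U^*hU=h(\cdot+\alpha)$. Let $Y$ be the operator belonging to the right side of (5). The one belonging to the left side is $W^*YW$, where $W:=T(A)^{-1}U^{-1}$. As $WJW^*=J$, replacing $Y$ by $W^*YW$ changes $YJYJ$ by a similarity. This proves (5).

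For (6), multiplicativity of determinants gives
$$
\Phi(h,X)=\Phi(h,\iota)+2\log\det(T(h)^{-1}Y).
$$
For $u\in\mathcal U$ and $v\in\mathcal U_-$ we have $\langle u,hu\rangle\ge2\operatorname{Re}\langle v,\iota^*u\rangle-\langle v,T(h^{-1})v\rangle$. Maximising over $v$ shows that $Y\ge K^*T(h^{-1})^{-1}K$, where $K:=\iota^*X$. The determinant is monotone on positive operators, so
$$
\det(T(h)^{-1}Y)\ge|\det K|^2e^{-\Phi(h,\iota)} .
$$
These two displays give (6). ∎

### 3.2 Two trace formulae are local

**Lemma 6.** *Let $c$ and $w$ be smooth matrix functions, with $c$ invertible, and set $\kappa:=(2\pi i)^{-1}c'c^{-1}$. Then $cDc^{-1}=D-\kappa$ and*
$$
\operatorname{tr}\big[(cPc^{-1}-P)(D+w)\big]=\int_{\mathbb T}\operatorname{tr}\big(\tfrac12\kappa^2+\kappa w\big)\,dx .\tag{7}
$$
*If $w$ is Hermitian, and $\Pi$ is an orthogonal projection with $\Pi-P\in\mathcal S$, then*
$$
\operatorname{tr}\big[(\Pi-P)(D+w)\big]\ge-\tfrac12\int_{\mathbb T}\operatorname{tr}w^2\,dx .\tag{8}
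$$

*Proof.* Let $P_k\in\{0,1\}$ be the diagonal entries of $P$. Entry $(j,k)$ of $[c,P]$ is $\hat c(j-k)(P_k-P_j)$. Summing over pairs with $j-k=m$,
$$
\sum(P_k-P_j)=m,\qquad\sum(P_k-P_j)(j+\tfrac12)=\tfrac12m^2 .
$$
Write $\delta:=(2\pi i)^{-1}\partial_x$. For smooth $e$ we obtain
$$
\operatorname{tr}([c,P]e)=\int\operatorname{tr}(\delta c\;e),\qquad \operatorname{tr}([c,P]eD)=-\tfrac12\int\operatorname{tr}(\delta c\;\delta e).
$$
Since $cPc^{-1}-P=[c,P]c^{-1}$, taking $e=c^{-1}w$ and $e=c^{-1}$ respectively gives (7).

For (8), solve $c_0'=-2\pi iwc_0$ with $c_0(0)=I$. The solution is unitary, so $c_0(1)=e^{-2\pi i\mu}$ for a Hermitian $\mu$ with $\|\mu\|\le\frac12$. Then $c:=c_0e^{2\pi i\mu x}$ is periodic and unitary, and $c(D+\mu)c^{-1}=D+w$. The left side of (8) equals
$$
\operatorname{tr}\big[(c^{-1}\Pi c-P)(D+\mu)\big]+\operatorname{tr}\big[(cPc^{-1}-P)(D+w)\big].
$$
Evaluate the first trace in an eigenbasis of $D+\mu$. The diagonal entries of both factors are nonnegative on $\mathcal U_+$ and nonpositive on $\mathcal U_-$, so this trace is nonnegative. By (7) the second trace is $\frac12\int\operatorname{tr}[(\kappa+w)^2-w^2]$, and $\kappa+w$ is Hermitian. ∎

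### 3.3 Damping costs at most the Dirichlet energy

**Lemma 7.** *Let $h_\sigma$ be a smooth path of metrics, and let $X_\sigma:=e^{-\sigma D}Xe^{\sigma D}$ for a frame $X$. Then*
$$
\frac{d}{d\sigma}\Phi(h_\sigma,X_\sigma)\le\frac12\int_{\mathbb T}\operatorname{tr}\Big[(h^{-1}\partial_\sigma h)^2+\frac{(h^{-1}\partial_xh)^2}{4\pi^2}\Big]dx .
$$

*Proof.* Drop the subscript $\sigma$, let dots denote $\partial_\sigma$, and put $\chi:=h^{-1}\dot h$. Differentiating $JhJ=h^{-1}$ gives $J\chi^*J=-\chi$. Differentiating the determinant, and conjugating by $JYJ$ under the trace, gives
$$
\dot\Phi=\operatorname{tr}\big(Y^{-1}\dot Y+J\dot YY^{-1}J\big)=2\operatorname{Re}\operatorname{tr}\big(Y^{-1}\dot Y-T(\chi)\big).
$$
The second equality uses $T(\chi)+JT(\chi)^*J=0$ and $Y^{-1}\dot Y-T(\chi)\in\mathcal S$.

Introduce the left inverse $X^+:=Y^{-1}X^*h$, the projection $\Pi:=XX^+$, and $F:=X-\iota$. Then
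$$
\Theta:=X^+-\iota^*=Y^{-1}X^*h\,(1-P-F\iota^*)\in\mathcal S,
$$
$$
\Pi-P=X\Theta+F\iota^*=FX^++\iota\Theta .
$$
From $Y=X^*hX$,
$$
\dot\Phi=2\operatorname{Re}\operatorname{tr}(X^+\chi X-\iota^*\chi\iota)+4\operatorname{Re}\operatorname{tr}(X^+\dot X).
$$
The first trace is $\operatorname{tr}(\Theta\chi X+\iota^*\chi F)=\operatorname{tr}[(\Pi-P)\chi]$. For the second, use $\dot X=-DF+FD$ and $X^+F=-\Theta\iota$ to get $-\operatorname{tr}[(\Pi-P)D]$. Therefore
$$
\dot\Phi=-4\operatorname{Re}\operatorname{tr}\big[(\Pi-P)(D-\tfrac12\chi)\big].\tag{9}
$$

Now conjugate by $b:=h^{1/2}$. The projection $\tilde\Pi:=b\Pi b^{-1}$ is orthogonal, and $\tilde\Pi-P\in\mathcal S$. Put $v:=b^{-1}\dot hb^{-1}$ and $\kappa:=(2\pi i)^{-1}b'b^{-1}$. Write $\kappa=\kappa_1+i\kappa_2$ with $\kappa_1,\kappa_2$ Hermitian, so that $\kappa_2=-b^{-1}h'b^{-1}/(4\pi)$. The trace in (9) equals
$$
\operatorname{tr}\big[(\tilde\Pi-P)(D-\kappa-\tfrac12v)\big]-\operatorname{tr}\big[(bPb^{-1}-P)(D-\kappa-\tfrac12v)\big].
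$$
By (8), the real part of the first trace is at least $-\frac12\int\operatorname{tr}(\kappa_1+\frac12v)^2$. By (7), the real part of the second is $-\frac12\int\operatorname{tr}(\kappa_1^2-\kappa_2^2+\kappa_1v)$. The terms containing $\kappa_1$ cancel in the difference. Hence
$$
\dot\Phi\le2\int\operatorname{tr}\big(\tfrac14v^2+\kappa_2^2\big),
$$
which is the stated bound. ∎

**Proof of Proposition 3.** One step of (3) consists of the map in (5) followed by damping for time $s$. By Lemma 7, then (5) and (4),
$$
\Phi(h_s,X_{n+1})\le\Phi(h_s,X_n)+\tfrac12\mathcal E .
$$
Iterate from $X_0=\iota$ and apply (6). ∎

## 4 Only constant profiles rotate at all frequencies

The following analogue of the theorem of Borg (1946) holds at one fixed energy. The frequency takes the place of the spectral parameter.

**Proposition 8 (rigidity).** *Let $f$ be Lipschitz and $E\in\mathbb R$. Suppose $Q\in L^4(\mathbb T^2)$ takes values in the real positive definite symmetric matrices of determinant one, and*
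$$
A(x)^{\mathsf T}Q(x+\alpha,\alpha)A(x)=Q(x,\alpha)\quad\text{for almost every }(x,\alpha).\tag{10}
$$
*Then $f$ is constant.*

### 4.1 The determinant detects the profile

**Lemma 9.** *For each $B>0$ there is $q_*\in(0,\frac12]$ with the following property. For $|q|\le q_*$ and real $g$ with $\|g\|_\infty\le B$, there is a nonzero number $\Lambda(q,g)$, continuous in $g\in L^\infty$, such that:*

1. *if $g$ is a trigonometric polynomial, then each $\tau_n$ is a polynomial in $q$, and $\frac1n\log|\tau_n(q)|\to\log|\Lambda(q,g)|$;*
2. *if $\ell$ is the least positive integer with $\hat g(\ell)\ne0$, then $\Lambda(q,g)=1-\ell|\hat g(\ell)|^2q^\ell+O(q^{\ell+1})$.*

*Proof.* Write $A$ in blocks $A_{\pm\pm}$, so that $A_{--}=T(A)$. For bounded $W:\mathcal U_-\to\mathcal U_+$ put $S_qW:=q^DWq^{-D}$. Here both outer factors are Hilbert–Schmidt, with squared norm $2|q|/(1-|q|^2)$. So for $|q|\le\frac12$ the trace norm obeys $\|S_qW\|_1\le4|q|\,\|W\|$. Define
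$$
\mathcal F_q(Z):=S_q\big[(A_{+-}+A_{++}Z)(A_{--}+A_{-+}Z)^{-1}\big].
$$
Fix a small trace norm ball about $0$ on which $\|A_{--}^{-1}A_{-+}Z\|_1\le\frac12$. For small $|q|$, the map $\mathcal F_q$ sends this ball into itself and has Lipschitz constant $O(|q|)$. All constants depend only on $B$. Its fixed point $Z$ therefore depends continuously on $g\in L^\infty$. Set
$$
\Lambda(q,g):=\det(1+A_{--}^{-1}A_{-+}Z).
$$

For a trigonometric polynomial, induction in (3) gives $X_n=(\iota+Z_n)\,\iota^*X_n$, where
$$
Z_0=0,\qquad Z_{n+1}=\mathcal F_q(Z_n),\qquad\tau_{n+1}=\tau_n\det(1+A_{--}^{-1}A_{-+}Z_n).
$$
So the Laurent polynomial $\tau_n$ is bounded near $q=0$, and is thus a polynomial. Also $\tau_{n+1}/\tau_n\to\Lambda$. This proves part 1.

Let $\Gamma$ be the scalar block of $g$ from negative to nonnegative modes. Its entries are $\hat g(j-k)$. Then
$$
\mathcal F_q(0)=\begin{bmatrix}0&S_q\Gamma\\0&0\end{bmatrix}=O(q^\ell),\qquad Z=\mathcal F_q(0)+O(q^{\ell+1})
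$$
in trace norm. Finally,
$$
\operatorname{tr}\big(A_{--}^{-1}A_{-+}\mathcal F_q(0)\big)=-\operatorname{tr}(\Gamma^*S_q\Gamma)=-\sum_{m\ge1}m|\hat g(m)|^2q^m ,
$$
which proves part 2. ∎

**Example (cosine continued).** Here $\Lambda=1-\lambda^2q+O(q^2)$. Thus $|\Lambda|>1$ for small negative $q$, at every energy and every $\lambda>0$.

### 4.2 An invariant form has negligible energy

Suppose that (10) holds with $f$ nonconstant. Apply Lemma 9 with $B=\|g\|_\infty$, and fix $q_0$ with $0<|q_0|\le q_*$ and
$$
|\Lambda(q_0,g)|>1 .\tag{11}
$$
We derive a contradiction. Constants $C$ below are independent of $t$ and $s$.

**Smooth the profile and the form.** For small $t>0$ choose a Fejér mean $g_t$ of $g$ with $\|g_t-g\|_\infty\le t$. It satisfies $\|g_t\|_\infty\le B$ and $\|g_t'\|_\infty\le\operatorname{Lip}f$. Let $A_t$ be the matrix $A$ with $g_t$ in place of $g$.

Let $\zeta\ge0$ be smooth, supported in $[-1,1]$, with integral one. Suppressing the argument $\alpha$, put
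$$
W_1(x):=\int\zeta(y)Q(x-ty)\,dy,\qquad m(x):=\int\zeta(y)\|Q(x-ty)\|\,dy,
$$
$$
W_0(x+\alpha):=A_t(x)^{-\mathsf T}W_1(x)A_t(x)^{-1}.
$$
Then $\|m\|_{L^4(\mathbb T^2)}\le C$. By (10), $m(x+\alpha)$ is comparable to $m(x)$, and
$$
W_1(x+\alpha)=\int\zeta(y)\,A(x-ty)^{-\mathsf T}Q(x-ty)A(x-ty)^{-1}dy .
$$
As $f$ is Lipschitz, $A(x-ty)^{-1}-A_t(x)^{-1}=O(t)$ for $|y|\le1$. Hence
$$
\|W_0\|+\|W_1\|\le Cm,\qquad\|W_1-W_0\|\le Ct\,m .\tag{12}
$$

Translations are continuous in $L^4$, so
$$
t\,\partial_xW_1=\int\zeta'(y)\,[Q(x-ty)-Q(x)]\,dy\to0\quad\text{in }L^4(\mathbb T^2).
$$
Also $\|\partial_xW_0(x+\alpha)\|\le C(\|\partial_xW_1(x)\|+m(x))$. Consequently
$$
\varepsilon(t):=t+t\|\partial_xW_0\|_{L^4}+t\|\partial_xW_1\|_{L^4}\to0\quad\text{as }t\to0 .
$$

**Interpolate across a thin strip.** For $0\le\sigma\le s$ set
$$
W:=\Big(1-\frac\sigma s\Big)W_0+\frac\sigma sW_1,\qquad h_\sigma:=\frac{W}{\sqrt{\det W}} .
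$$
For almost every $\alpha$ this is a smooth path of metrics, and it satisfies (4) for $A_t$. Denote its energy by $\mathcal E(\alpha)$.

Concavity of $\sqrt{\det}$ gives $\det W\ge1$, so $\|W^{-1}\|\le\|W\|\le Cm$. For either derivative $\partial$, the matrix $h^{-1}\partial h$ is the traceless part of $W^{-1}\partial W$. Therefore $\operatorname{tr}(h^{-1}\partial h)^2\le Cm^2\|\partial W\|^2$. By (12) and Hölder's inequality,
$$
\int_{\mathbb T}\mathcal E(\alpha)\,d\alpha\le C\Big(\frac{t^2}s+\frac{s\,\varepsilon(t)^2}{t^2}\Big).
$$
Choose $s:=t^2/\varepsilon(t)$, which is at most $t$. Then $\int\mathcal E\,d\alpha\le C\varepsilon(t)$.

**Proof of Proposition 8.** Let $\tau_n$ be the determinants for $g_t$. Take $t$ so small that $e^{-s}\ge\frac34$. The Poisson kernel of the circle $|q|=e^{-s}$ at $q_0$ is then at most $5$. Since $\tau_n$ is a polynomial,
$$
\frac1n\log|\tau_n(q_0)|\le5\int_{\mathbb T}\frac1n\log^+|\tau_n(e^{-s-2\pi i\alpha})|\,d\alpha .
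$$
For fixed $t$ the integrand is bounded uniformly in $n$ and $\alpha$. To see this, apply Proposition 3 to the path $h_\sigma(x+\alpha)=(A_tA_t^{\mathsf T})(x)^{\sigma/s-1}$, for which $h_s=I$.

Applied instead to the interpolating path, Proposition 3 bounds the upper limit of the integrand by $\mathcal E(\alpha)/8$. The reverse Fatou lemma and Lemma 9 give
$$
\log|\Lambda(q_0,g_t)|\le C\varepsilon(t).
$$
Letting $t\to0$ yields $|\Lambda(q_0,g)|\le1$, contrary to (11). ∎

## 5 The local models grow at almost every energy

Rigidity now combines with Kotani theory.

**Proposition 10 (positivity).** *Under Assumption 1, $L(E)>0$ for almost every $E\in\mathbb R$.*

Write $G_a(z):=\langle\delta_0,(H^a-z)^{-1}\delta_0\rangle$ for $\operatorname{Im}z>0$. We use two classical results.

- **Kotani's theorem** (Kotani 1984, Simon 1983). For almost every member of a bounded ergodic family, $\operatorname{Re}G(E+i0)=0$ at almost every energy where the Lyapunov exponent vanishes.
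- **Plessner's theorem** (Plessner 1927). Let a function be holomorphic in the upper half-plane. At almost every real point, either it has a finite nontangential limit, or it maps every truncated Stolz angle onto a dense subset of $\mathbb C$.

### 5.1 A common reflectionless set is null

**Lemma 11.** *Let $\mathcal Z\subset\mathbb R$ be a Borel set. Suppose that for a dense set of $a\in\mathbb T^{r+1}$ we have $\operatorname{Re}G_a(E+i0)=0$ for almost every $E\in\mathcal Z$. Then $\mathcal Z$ has Lebesgue measure zero.*

*Proof.* Suppose not. Let $w(z)$ be the harmonic measure of $\mathbb R\setminus\mathcal Z$ seen from $z$. The harmonic function $\arg G_a\in(0,\pi)$ is the Poisson integral of its boundary values. So for the given $a$,
$$
\big|\arg G_a(z)-\tfrac\pi2\big|\le\tfrac\pi2\,w(z).\tag{13}
$$
As $G_a(z)$ is continuous in $a$, (13) holds for all $a$. In particular it holds for $G(x,\alpha,z)$, the Green function of the potential $f(x+\alpha k)$.

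At a density point $E$ of $\mathcal Z$, the function $w$ tends to zero nontangentially. By (13), $\operatorname{Re}G^4\ge\frac12|G|^4$ in a truncated Stolz angle at $E$, for all $(x,\alpha)$. The holomorphic function $\iint G^4\,dx\,d\alpha$ thus has nonnegative real part there. By Plessner's theorem, for almost every $E\in\mathcal Z$,
$$
\limsup_{\eta\downarrow0}\iint_{\mathbb T^2}|G(x,\alpha,E+i\eta)|^4\,dx\,d\alpha<\infty .\tag{14}
$$

Let $u_\pm$ be the solutions at energy $z$ that are square summable at $\pm\infty$. Put $v_\pm:=(u_\pm(0),u_\pm(-1))^{\mathsf T}$ and
$$
\Sigma(x,\alpha,z):=\frac{v_+v_-^{\mathsf T}+v_-v_+^{\mathsf T}}{2\det[v_+,v_-]} .
$$
This is the block of the resolvent on the sites $\{0,-1\}$, with $\frac12$ subtracted from the off-diagonal entries. So $\operatorname{Im}\Sigma\ge0$, and the diagonal entries are $G(x,\alpha,z)$ and $G(x-\alpha,\alpha,z)$. Directly from the formula, with $A$ taken at energy $z$,
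$$
\det\Sigma=-\tfrac14,\qquad\Sigma(x+\alpha,\alpha,z)=A(x)\Sigma(x,\alpha,z)A(x)^{\mathsf T}.\tag{15}
$$

Choose a density point $E$ of $\mathcal Z$ such that (14) holds, the level set $\{f=E\}$ is null, and $\Sigma(x,\alpha,E+i0)$ exists for almost every $(x,\alpha)$. By Fubini's theorem, almost every $E\in\mathcal Z$ qualifies.

By (13), $\operatorname{Re}\Sigma(x,\alpha,E+i0)$ has zero diagonal. Let $c$ be its off-diagonal entry. The real part of the $(1,1)$ entry of the second identity in (15) reads $0=-2g(x)c(x,\alpha)$. Hence $c=0$ almost everywhere.

So $2\operatorname{Im}\Sigma$ has determinant one and is positive definite. Its trace lies in $L^4(\mathbb T^2)$ by (14) and Fatou's lemma. By (15), $Q:=(2\operatorname{Im}\Sigma)^{-1}\in L^4$ satisfies (10). This contradicts Proposition 8. ∎

**Proof of Proposition 10.** Let $\mathcal Z:=\{L=0\}$. By Fubini's theorem, for almost every $a_r$ the exponent $\gamma(a_r,\cdot)$ vanishes almost everywhere on $\mathcal Z$. Kotani's theorem then supplies the hypothesis of Lemma 11. ∎

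### 5.2 Application: every butterfly has wings

**Corollary 12.** *Let $f$ be Lipschitz and nonconstant. The energies that lie in the spectra of all the periodic operators with potentials $f(x+\alpha k)$, for $x\in\mathbb T$ and $\alpha\in\mathbb Q$, form a closed set of measure zero.*

*Proof.* A periodic operator has $\operatorname{Re}G(E+i0)=0$ almost everywhere on its spectrum. Apply Lemma 11 with $r=1$ to the intersection of these spectra. ∎

## 6 Localisation emerges from the local models

We return to the operator (1) and prove the main result.

**Theorem 13 (localisation).** *Under Assumption 1:*

1. *for almost every $E\in\mathbb R$, the limit $\lim_{N\to\infty}\frac1N\log\|\mathcal A_N(E)\|$ exists and equals $L(E)>0$;*
2. *for every $\beta\in\mathbb R$, the operator $H_\beta$ has no absolutely continuous spectrum;*
3. *for almost every $\beta$, the operator $H_\beta$ has pure point spectrum, and each eigenfunction $u$, with eigenvalue $E$, satisfies*
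$$
\lim_{n\to\infty}\frac1n\log\big(|u(n)|+|u(n+1)|\big)=-L(E)<0 .
$$

Part 1 needs convergence along the full sequence of $N$. We obtain it by adding a rate to the averaging result of Krüger (2010). Below, $c>0$ and $C$ are constants that may change from line to line.

### 6.1 The local models are equidistributed

**Lemma 14.** *If $F:\mathbb T^{r+1}\to[-1,1]$ has Lipschitz constant at most $K\ge1$, then*
$$
\Big|\frac1N\sum_{n=1}^NF(a(n))-\int F\,da\Big|\le CKN^{-c}.
$$

*Proof.* For nonzero $\mathbf m\in\mathbb Z^{r+1}$ put $\psi:=\sum_im_i\Delta^i\varphi$. Let $j$ be the least index with $m_j\ne0$, and let $l:=r-j+2\ge2$. Take $M$ large and $|\mathbf m|\le M^{1/2}$. Because $\rho$ is not an integer, on $[M,2M]$ we have
$$
|\psi^{(l)}|\asymp\xi:=|m_j|M^{\rho-r-2},\qquad M^{\rho-r-2}\le\xi\le M^{-1/2}.
$$
Set $d:=2^{l-1}$. Van der Corput's test (Titchmarsh 1986, Theorems 5.9 and 5.13) bounds $\sum e^{2\pi i\psi(n)}$ over any subinterval of $[M,2M]$ by
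$$
CM\xi^{1/(2d-2)}+CM^{1-2/d}\xi^{-1/(2d-2)}\le CM^{1-c}.
$$
The last step uses $d\le2d-2$ and $\rho>r$.

Discard the terms with $n\le N^{1/2}$ and sum over dyadic blocks. This gives
$$
\Big|\sum_{n\le N}e^{2\pi i\mathbf m\cdot a(n)}\Big|\le CN^{1-c}\quad\text{for }0<|\mathbf m|\le N^{1/4}.
$$
Replacing $F$ by its Fejér mean of degree $n_0$ changes it by at most $CKn_0^{-1/2}$, and leaves $O(n_0^{r+1})$ frequencies. Take $n_0$ to be a small power of $N$. ∎

### 6.2 Transfer matrices grow at the averaged rate

Fix $R>2+\|f\|_\infty$, and define Chebyshev polynomials by $C_j(R\cos\vartheta):=\cos j\vartheta$. For self-adjoint $H,H'$ of norm at most $R$, the three-term recurrence gives
$$
\|C_j(H)-C_j(H')\|\le j^2\|H-H'\|/R .\tag{16}
$$

Define a probability measure $\nu$ by $\int p\,d\nu:=\int\langle\delta_0,p(H^a)\delta_0\rangle\,da$ for polynomials $p$. Averaging the Thouless formula (Avron & Simon 1983) over $a_r$ gives, for almost every $E$,
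$$
L(E)=\int\log|E-y|\,d\nu(y).
$$
Let $I$ be one of the four intervals $[1,N]$, $[2,N]$, $[1,N-1]$, $[2,N-1]$. Let $H_I$ be the restriction of $H_0$ to $I$, and $\nu_I$ its normalised eigenvalue counting measure.

**Compare moments.** The entry $\langle\delta_n,C_j(H_I)\delta_n\rangle$ is bounded by one and depends only on sites within distance $j$ of $n$. Omit $O(j)$ sites near the ends of $I$. At the other sites, (2) and (16) show that this entry differs from $F_j(a(n))$ by $O(j^{r+3}n^{\rho-r-1})$, where
$$
F_j(a):=\langle\delta_0,C_j(H^a)\delta_0\rangle .
$$
By (16), $F_j$ has Lipschitz constant $O(j^{r+2})$. Lemma 14 now gives
$$
e_j:=\Big|\int C_j\,d(\nu_I-\nu)\Big|\le\min(2,\,Cj^{r+3}N^{-c}).
$$

**Compare determinants.** Use the cosine series
$$
\log|\cos\vartheta-\cos\vartheta'|=-\log2-\sum_{j\ge1}\frac2j\cos j\vartheta\cos j\vartheta' .
$$
With $E=R\cos\vartheta$, Parseval's identity yields
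$$
\frac1\pi\int_0^\pi\Big|\frac{\log|\det(E-H_I)|}{|I|}-L(E)\Big|^2d\vartheta=\sum_{j\ge1}\frac{2e_j^2}{j^2}\le CN^{-c}.
$$
Up to sign, the four entries of $\mathcal A_N(E)$ are these four determinants. Hence
$$
\int_0^\pi\Big|\frac1N\log\|\mathcal A_N(E)\|-L(E)\Big|^2d\vartheta\le CN^{-c}.
$$

The right side is summable along $N_i:=\lfloor i^{2/c}\rfloor$, so convergence holds almost everywhere along this subsequence. Moreover $N_{i+1}/N_i\to1$, and $\log\|\mathcal A_N\|$ changes by at most $C$ per step. So the full sequence converges for almost every $E\in[-R,R]$. Since $R$ is arbitrarily large, Proposition 10 completes part 1 of Theorem 13.

### 6.3 Growth gives point spectrum

Let $\mathcal G$ be the Borel set of full measure on which part 1 holds. For $E\in\mathcal G$, the deterministic Oseledets theorem (Ruelle 1979) gives a one dimensional space of solutions with exponential rate $-L(E)$. Every other solution has rate $+L(E)$.

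Let $\mu_\beta$ be the spectral measure of $H_\beta$ for the cyclic vector $\delta_1$. For $\mu_\beta$-almost every $E$, the solution with $u(0)=\beta u(1)$ is polynomially bounded (Last & Simon 1999, Section 2). If also $E\in\mathcal G$, this solution must be the decaying one, so $E$ is an eigenvalue. Thus $\mu_\beta$ is pure point on $\mathcal G$. The complement of $\mathcal G$ has Lebesgue measure zero, which proves part 2.

The family $H_\beta=H_0+\beta\langle\delta_1,\cdot\rangle\delta_1$ obeys the spectral averaging identity $\int\mu_\beta(S)\,d\beta=|S|$ for Borel sets $S$ (Simon & Wolff 1986). So $\mu_\beta(\mathbb R\setminus\mathcal G)=0$ for almost every $\beta$. For such $\beta$ the spectrum is pure point. Every eigenvalue carries positive $\mu_\beta$-mass and so lies in $\mathcal G$. This proves part 3. ∎

## 7 Conclusion

Every nonconstant Lipschitz profile, sampled along a non-integer power $\rho>1$, localises at every coupling. The decay rate $L(E)$ depends only on the profile and on $\lfloor\rho\rfloor$. The proof never locates a spectral gap. It shows that the gaps cannot all avoid a set of positive measure, because otherwise a determinant holomorphic in the frequency would violate the maximum principle.

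The restriction to almost every boundary condition is necessary. The essential spectrum is the interval $[\min f-2,\max f+2]$ (Krüger 2009). For a dense $G_\delta$ set of $\beta$ this interval contains no eigenvalues (Gordon 1994, del Rio, Makarov & Simon 1994), and by Theorem 13 the spectrum there is then singular continuous.

Three questions are not answered here. First, the estimate (12) uses the Lipschitz condition, so merely continuous profiles need a further idea. Second, the argument gives no explicit lower bound for $L(E)$. Third, for integer $\rho$ the leading coefficient does not drift, so the skew-shift conjecture for the cosine (Damanik & Strungaru 2026) lies outside this analysis.
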